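\documentclass[a4paper, 10pt, parskip=half]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{lmodern, amsmath, amssymb, amsthm, mathtools, hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\eps}{\varepsilon}
\newcommand{\defs}{\coloneqq}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sD}{\mathsf{D}}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\setkomafont{title}{\normalfont\Large}
\title{Partial regularity for the three-dimensional nematic liquid crystal flow with directors in a hemisphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

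\begin{document}
\maketitle

\KOMAoptions{abstract=true}
\begin{abstract}
\noindent
The simplified Ericksen--Leslie system
\begin{align}\tag{$\star$}
  \begin{cases}
    u_t + (u \cdot \nabla) u = \Delta u - \nabla P - \nabla \cdot (\nabla d \odot \nabla d), \quad \nabla \cdot u = 0, \\
    d_t + (u \cdot \nabla) d = \Delta d + |\nabla d|^2 d, \quad |d| = 1,
  \end{cases}
\end{align}
describes the flow of a nematic liquid crystal. In three dimensions, Lin and Wang have constructed global weak solutions for data of arbitrary finite energy whose director lies in a closed hemisphere.\\[2pt]
We show that in $\R^3$ all such data admit a global weak solution to which both Leray's structure theorem and the Caffarelli--Kohn--Nirenberg theorem extend. It is smooth outside a bounded set of times of $\frac12$-dimensional Hausdorff measure zero, and its singular set in space-time has one-dimensional parabolic Hausdorff measure zero. The proof combines a functional with rebalanced summands, borrowed from the theory of chemotaxis-fluid systems, with a new inequality: for maps into a hemisphere, the tension field controls the covariant Hessian in $L^2$ with an absolute constant.\\[5pt]
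\textbf{AMS Classification (2020):} 35B65 (primary); 35Q35, 58E20, 76A15 (secondary)
\end{abstract}

\section{Introduction}
A nematic liquid crystal consists of elongated molecules which are carried along by a viscous fluid and which push back on it whenever their orientation is distorted. A widely studied simplification of the Ericksen--Leslie theory of this interplay, due to Lin (\cite{Lin89}), reads
\begin{align}\label{prob}
  \begin{cases}
    u_t + (u \cdot \nabla) u = \Delta u - \nabla P - \nabla \cdot (\nabla d \odot \nabla d), \quad \nabla \cdot u = 0 & \text{in $\R^3 \times (0, \infty)$}, \\
    d_t + (u \cdot \nabla) d = \Delta d + |\nabla d|^2 d & \text{in $\R^3 \times (0, \infty)$}, \\
    (u, d)(\cdot, 0) = (u_0, d_0) & \text{in $\R^3$}.
  \end{cases}
\end{align}
Here $u$ is the velocity, $P$ is the pressure, the director $d = (d_1, d_2, d_3)$ takes values in the unit sphere $\Sp$, and $(\nabla d \odot \nabla d)_{ij} = \partial_i d \cdot \partial_j d$.

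Thus \eqref{prob} couples the Navier--Stokes equations to the harmonic map heat flow. Its planar version has global weak solutions with finitely many singular times (\cite{LLW}, \cite{Hong}). In three dimensions, smooth solutions may blow up (see \cite{HLLW} for examples in a ball), and the energy law
\begin{align}\label{eq:law}
  \frac12 \ddt \int \big(|u|^2 + |\nabla d|^2\big) + \int |\nabla u|^2 + \int \big|\Delta d + |\nabla d|^2 d\big|^2 = 0
\end{align}
does not by itself allow one to pass to the limit in $\nabla d \odot \nabla d$. The principal existence result for large data is that of Lin and Wang (\cite{LW}). By a blow-up analysis of Ginzburg--Landau approximations, they obtain global weak solutions whenever $d_0$ maps into a closed hemisphere.

For the Navier--Stokes equations, much more than existence is known. The singular times of Leray's solutions have $\frac12$-dimensional Hausdorff measure zero (\cite{Leray}, \cite{Scheffer}), and the singular points of suitable weak solutions have one-dimensional parabolic Hausdorff measure zero (\cite{CKN}). Results of these types are also available for fluids coupled to chemotaxis (\cite{Winkler}, \cite{Fuest}, \cite{CLWW}) or to a Vlasov equation (\cite[Section~10]{Li}).

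For liquid crystals, Lin and Liu (\cite{LL}) have proved partial regularity when the constraint $|d| = 1$ is replaced by a fixed penalization, which removes the term $|\nabla d|^2 d$. For \eqref{prob} itself, there are local regularity criteria for solutions with $\nabla^2 d \in L^2$ (\cite{HW}). This property can be extracted from \eqref{eq:law} if $d$ stays in a small spherical cap (cf.\ \cite{JJW}) or, in two dimensions, if $\inf d_3 > 0$ (\cite{LLZ}). To the best of our knowledge, it has remained open whether the data considered by Lin and Wang give rise to partially regular solutions. We answer this question for the Cauchy problem.

\begin{theorem}\label{th:main}
There is an absolute constant $C > 0$ with the following property. Let
\begin{align}
  u_0 &\in L^2(\R^3; \R^3) \text{ satisfy } \nabla \cdot u_0 = 0, \label{eq:u0}\\
  d_0 &\colon \R^3 \to \Sp \text{ satisfy } \nabla d_0 \in L^2(\R^3) \text{ and } d_0 \cdot e_3 \ge 0 \text{ a.e.}, \label{eq:d0}
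\end{align}
and set $\mathcal E_0 \defs \frac12 \int (|u_0|^2 + |\nabla d_0|^2)$. Then \eqref{prob} has a global weak energy solution $(u, d, P)$ in the sense of Definition~\ref{def:sol} with $d_3 \ge 0$ and $\nabla d \in L^2((0, \infty); L^6(\R^3))$ for which the following holds.
\begin{enumerate}
\item There are $T_\star \in [0, C \mathcal E_0^2]$ and pairwise disjoint open intervals $I_\iota \subseteq (0, T_\star)$, $\iota \in \mathcal I \subseteq \N$, such that $(u, d, P)$ is a $C^\infty$ solution in $\R^3 \times E$, where
\begin{align*}
  E = \bigcup_{\iota \in \mathcal I} I_\iota \cup (T_\star, \infty).
\end{align*}
Moreover, $\sum_{\iota \in \mathcal I} |I_\iota|^{1/2} \le C \mathcal E_0$ and $\mathcal H^{1/2}((0, \infty) \setminus E) = 0$.
\item The set $\Sigma$ of points in $\R^3 \times (0, \infty)$ having no neighbourhood in which $|u| + |\nabla d|$ is essentially bounded has one-dimensional parabolic Hausdorff measure $\mathcal P^1(\Sigma) = 0$.
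\end{enumerate}
\end{theorem}

\begin{remark}
For constant $d$, \eqref{prob} is the Navier--Stokes system, so any reduction of the dimensions $\frac12$ and $1$ would have to be achieved there as well. The role of the hemisphere is illustrated by $(u, d) = (0, \frac{x}{|x|})$, a steady solution of locally finite energy which is singular at all times. Theorem~\ref{th:main} concerns the solution constructed below, which we do not claim to coincide with the one from \cite{LW}. The Dirichlet problem in bounded domains, also considered in \cite{LW}, is not treated here.
\end{remark}

\paragraph{Main ideas.}
Leray's argument needs a functional which is integrable in time and satisfies a superlinear ordinary differential inequality (ODI). The usual candidate $\int |\nabla u|^2 + \int |\Delta d|^2$ is not controlled by the dissipation in \eqref{eq:law}. Indeed, for $d = (\cos\vartheta, \sin\vartheta, 0)$ the tension field $\tau = \Delta d + |\nabla d|^2 d$ satisfies $|\tau| = |\Delta \vartheta|$, whereas $|\Delta d|^2 = |\Delta\vartheta|^2 + |\nabla\vartheta|^4$.

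We use instead the key idea of Fuest (\cite{Fuest}): one summand of the functional is raised to a power, chosen so that both summands have the same integrability in time. This leads to
\begin{align*}
  y \defs y_1^\mu + y_2, \qquad y_1 \defs \int |\nabla d|^6, \qquad y_2 \defs \int |\nabla u|^2.
\end{align*}
In contrast to the buoyancy force in \cite{Fuest}, the elastic force is of the same order as the convection term. Absorbing it into the dissipation of $y_1^\mu$ costs $y_1^{1-\mu} \int |\tau|^2$, while the curvature of $\Sp$ contributes $y_1^{\mu + 2/3}$. For $\mu = \frac13$, these terms are bounded by $y^2 \int |\tau|^2$ and $y^3$, which is exactly what the dimension $\frac12$ requires.

It then remains to show that $y_1^{1/3}$ is integrable in time. This is the purpose of our main new estimate: if $H$ denotes the part of $\nabla^2 d$ tangent to $\Sp$, then
\begin{align}\label{eq:intro:coer}
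  \int \zeta^2 |H|^2 \le c \int \zeta^2 |\tau|^2 + c \int |\nabla \zeta|^2 |\nabla d|^2
\end{align}
for all smooth maps with $d_3 > 0$ and all $\zeta \in C_c^\infty(\R^3)$. The constant depends neither on the energy nor on $\inf d_3$. We prove \eqref{eq:intro:coer} by adding the Bochner identities for $d$ and for $\ln d_3$, both weighted with $d_3^2$. The latter is exploited through the trace inequality, in the manner of Li and Yau (\cite{LY}). Since \eqref{eq:intro:coer} is local, it also opens the way to the arguments of \cite{CKN}, \cite{Lin98} and \cite{LS}, which we adapt to prove part~(ii).

\paragraph{Plan of the paper.}
Section~\ref{sec:approx} provides approximate solutions. We prove \eqref{eq:intro:coer} in Section~\ref{sec:coer} and the ODI in Section~\ref{sec:odi}, and pass to the limit in Section~\ref{sec:limit}. The two singular sets are estimated in Sections~\ref{sec:time} and~\ref{sec:spacetime}.

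\paragraph{Notation.}
We fix $u_0, d_0$ as in \eqref{eq:u0}--\eqref{eq:d0}. Unlabelled integrals and the norms $\|\cdot\|_p$ refer to $\R^3$, and $c$ denotes absolute constants which may change from line to line. To a map $d$ into $\Sp$ we associate
\begin{gather*}
  v \defs |\nabla d|, \qquad G \defs \nabla d \odot \nabla d, \qquad H_{ij} \defs \partial_i\partial_j d + G_{ij} d, \\
  \tau \defs \Delta d + v^2 d, \qquad f_i \defs \partial_i d \cdot \tau, \qquad R \defs v^4 - |G|^2,
\end{gather*}
and we write $U \defs (u, \nabla d)$. If $d$ is smooth, then $\partial_i d$ and $H_{ij}$ are orthogonal to $d$, whence
\begin{align}\label{eq:basic}
  \begin{gathered}
  |\nabla^2 d|^2 = |H|^2 + |G|^2, \qquad |\Delta d|^2 = |\tau|^2 + v^4, \qquad |\tau|^2 \le 3|H|^2, \\
  |\nabla v| \le |H| \text{ a.e.}, \qquad |\nabla G| \le 2 v |H|, \qquad \nabla \cdot G = f + \tfrac12 \nabla v^2.
  \end{gathered}
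\end{align}
As $\nabla d$ maps $\R^3$ into the plane $d^\perp$, it has two singular values $\sigma_1 \ge \sigma_2 \ge 0$, and
\begin{align}\label{eq:R}
  v^2 = \sigma_1^2 + \sigma_2^2, \qquad 0 \le R = 2\sigma_1^2\sigma_2^2 \le \tfrac12 v^4.
\end{align}

\section{Global solutions to regularized problems}\label{sec:approx}
For $\eps \in (0, 1)$, let $J_\eps$ be the convolution with a standard nonnegative radial mollifier supported in $B_\eps(0)$. We first move the initial director into the open hemisphere.

\begin{lemma}\label{lm:data}
There are smooth maps $d_{0\eps} \colon \R^3 \to \Sp$, each equal to a constant $\bar d_\eps$ outside a compact set, such that $\inf d_{0\eps} \cdot e_3 > 0$ and $\sup_\eps \|\nabla d_{0\eps}\|_2 < \infty$, and such that $d_{0\eps} \to d_0$ a.e.\ and $\nabla d_{0\eps} \to \nabla d_0$ in $L^2$ as $\eps \searrow 0$.
\end{lemma}
\begin{proof}
The stereographic projection $\pi$ from $-e_3$ maps the closed upper hemisphere diffeomorphically onto the closed unit disc. Since $g \defs \pi \circ d_0$ has its gradient in $L^2$, we have $g - \bar g \in L^6$ for some point $\bar g$ of that disc. Take $\chi \in C_c^\infty(\R^3; [0, 1])$ with $\chi = 1$ in $B_1(0)$ and put
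\[
  g_\eps \defs (1 - \eps)\big(\bar g + \chi(\eps\,\cdot)\, J_\eps (g - \bar g)\big).
\]
Then $|g_\eps| \le 1 - \eps$ by convexity, and $g_\eps \to g$ a.e. As $\|\nabla(\chi(\eps\,\cdot))\|_3$ does not depend on $\eps$, H\"older's inequality shows that $\nabla g_\eps$ is bounded and converges to $\nabla g$ in $L^2$. Hence $d_{0\eps} \defs \pi^{-1} \circ g_\eps$ is as required.
\end{proof}

With $b_\eps \defs J_\eps u_\eps$, we consider the Leray-type regularization
\begin{align}\label{prob:approx}
  \begin{cases}
    u_{\eps t} + (b_\eps \cdot \nabla) u_\eps = \Delta u_\eps - \nabla P_\eps - J_\eps \nabla \cdot G_\eps, \quad \nabla \cdot u_\eps = 0, \\
    d_{\eps t} + (b_\eps \cdot \nabla) d_\eps = \Delta d_\eps + v_\eps^2 d_\eps, \\
    (u_\eps, d_\eps)(\cdot, 0) = (J_\eps u_0, d_{0\eps}),
  \end{cases}
\end{align}
where $P_\eps = (-\Delta)^{-1} \nabla \cdot \nabla \cdot (b_\eps \otimes u_\eps + J_\eps G_\eps)$. It retains the constraint $|d_\eps| = 1$. In proofs, we omit the index $\eps$ when it is fixed.

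\begin{lemma}\label{lm:approx}
For each $\eps \in (0, 1)$, \eqref{prob:approx} has a solution with $(u_\eps, d_\eps - \bar d_\eps) \in C^\infty([0, \infty); W^{k, 2})$ for all $k \in \N$, $|d_\eps| = 1$ and $d_\eps \cdot e_3 > 0$. It satisfies
\begin{align}\label{eq:energy}
  \frac12 \|U_\eps(t)\|_2^2 + \int_0^t \!\! \int \big(|\nabla u_\eps|^2 + |\tau_\eps|^2\big) = \frac12 \|U_\eps(0)\|_2^2 \qquad \text{for all $t > 0$}
\end{align}
and, for each $k \in \N_0$ and some $C_k$ depending only on $k$,
\begin{align}\label{eq:Hk}
  \ddt \|U_\eps\|_{W^{k, 2}}^2 + \|\nabla U_\eps\|_{W^{k, 2}}^2 \le C_k (1 + \|U_\eps\|_\infty)^4 \|U_\eps\|_{W^{k, 2}}^2.
\end{align}
\end{lemma}
\begin{proof}
After applying the Helmholtz projection $\mathbb P$, \eqref{prob:approx} is a semilinear heat equation for $(u, d - \bar d)$. Its nonlinearity is Lipschitz on bounded sets from $W^{k, 2} \times W^{k+1, 2}$ to $W^{k-1, 2} \times W^{k, 2}$ for each $k \ge 2$. The contraction principle and parabolic smoothing thus yield a solution of the stated regularity on a maximal interval $[0, T)$, where $T = \infty$ unless the $W^{2, 2} \times W^{3, 2}$ norm blows up.

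Let $\mathcal L \defs \partial_t + b \cdot \nabla - \Delta$. Since $\mathcal L(|d|^2 - 1) = 2v^2(|d|^2 - 1)$ and $\mathcal L d_3 = v^2 d_3$, the maximum principle gives $|d| = 1$ and $d_3 \ge \inf d_3(\cdot, 0) > 0$. Using $d_t = \tau - (b \cdot \nabla) d$ and \eqref{eq:basic}, we compute
\begin{align}
  \tfrac12 (v^2)_t + |\tau|^2 &= \nabla \cdot (f - Gb) + b \cdot f, \label{eq:loc:d}\\
  \tfrac12 (|u|^2)_t + |\nabla u|^2 &= \tfrac12 \Delta |u|^2 - \nabla \cdot \big(\tfrac12 |u|^2 b + (P + \tfrac12 J v^2) u\big) - u \cdot Jf, \label{eq:loc:u}
\end{align}
and integrating the sum gives \eqref{eq:energy}. Next, we write
\begin{align}\label{eq:mild}
  u_t - \Delta u = - \mathbb P \nabla \cdot (b \otimes u + JG), \qquad
  (\nabla d)_t - \Delta \nabla d = \nabla \big(v^2 d - (b \cdot \nabla) d\big).
\end{align}
By the Moser product estimate and $|d| = 1$, both expressions in parentheses on the right are bounded in $W^{k, 2}$ by a multiple of $(1 + \|U\|_\infty)^2 \|U\|_{W^{k, 2}}$. This implies \eqref{eq:Hk}.

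Suppose that $T < \infty$. Differentiating the equation for $d$ gives
\begin{align}\label{eq:bochner}
  \mathcal L v^2 = -2|H|^2 + 2R - 2 \nabla b : G.
\end{align}
As in the gradient estimates for harmonic maps (cf.\ \cite{Choi}), we consider $w \defs v^2/d_3^2$ and find
\begin{align*}
  \mathcal L w - 2 \nabla \ln d_3 \cdot \nabla w
  = \frac{\mathcal L v^2 - 2v^4}{d_3^2} + \frac{2 \nabla v^2 \cdot \nabla d_3}{d_3^3} - \frac{2 v^2 |\nabla d_3|^2}{d_3^4}
  \le - \frac{2}{d_3^2} \Big(|H| - \frac{v |\nabla d_3|}{d_3}\Big)^2 + 2 |\nabla b| w.
\end{align*}
For fixed $\eps$, \eqref{eq:energy} bounds $b$ and $\nabla b$ in $L^\infty$. Thus $w$, and with it $v$, is bounded in $\R^3 \times (0, T)$. We now recall the standard estimate
\begin{align}\label{eq:semigroup}
  \|e^{t\Delta} \mathbb P \nabla \cdot F\|_q + \|\nabla e^{t\Delta} F\|_q \le C_{p, q}\, t^{-\frac12 - \frac32(\frac1p - \frac1q)} \|F\|_p, \qquad 1 \le p \le q \le \infty.
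\end{align}
With $p = q = \infty$, Duhamel's formula and the singular Gr\"onwall lemma show that $u$ is bounded as well. Together with \eqref{eq:Hk} and $\ddt \|d - \bar d\|_2^2 \le 4\|v\|_2^2$, this contradicts the blow-up criterion.
\end{proof}

A bound in $L^6$ produces higher regularity uniformly in $\eps$.

\begin{lemma}\label{lm:smoothing}
For all $k \in \N$ and $L, \eta > 0$ there is $C > 0$ with the following property: if $\eps \in (0, 1)$, $t \ge \eta$ and $\|U_\eps\|_6 \le L$ in $[t - \eta, t]$, then $\|U_\eps(t)\|_{W^{k, 2}} \le C$.
\end{lemma}
\begin{proof}
The expressions in parentheses on the right of \eqref{eq:mild} are bounded in $L^p$ by $c\|U\|_{2p}^2$. We apply Duhamel's formula and \eqref{eq:semigroup}, first with $(p, q) = (3, 12)$ and then with $(p, q) = (6, \infty)$. The time singularities have the orders $\frac78$ and $\frac34$, so we obtain a bound for $\|U\|_\infty$ in $[t - \frac\eta2, t]$.

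On this interval, \eqref{eq:Hk} turns a $W^{j, 2}$ bound at one time into a $W^{j, 2}$ bound at all later times and a bound for the time integral of $\|U\|_{W^{j+1, 2}}^2$. The latter provides a $W^{j+1, 2}$ bound at some time at most $\frac{\eta}{2k}$ later. Starting from \eqref{eq:energy}, we conclude after $k$ steps.
\end{proof}

\section{A new coercivity inequality}\label{sec:coer}
In this section, $d \colon \R^3 \to \Sp$ is any smooth map with $\phi \defs d_3 > 0$. We set
\begin{align*}
  a \defs \phi v^2, \qquad n \defs \frac{|\nabla \phi|^2}{\phi}, \qquad M \defs \nabla^2 \phi - \frac{\nabla \phi \otimes \nabla \phi}{\phi}, \qquad X \defs \tfrac12 \nabla v^2 - f.
\end{align*}
Then $\Delta \phi = \tau_3 - a$ and $\operatorname{tr} M = \Delta \phi - n$. The hemisphere condition enters through the signs $a, n \ge 0$, thanks to which both quantities are controlled by
\begin{align}\label{eq:an}
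  a + n = \tau_3 - \operatorname{tr} M \le |\tau| + \sqrt3 |M|.
\end{align}
Since $f_i = \partial_i d \cdot \Delta d$, \eqref{eq:basic} moreover shows that
\begin{align}\label{eq:X}
  \nabla \cdot X = |\nabla^2 d|^2 - |\Delta d|^2 = |H|^2 - |\tau|^2 - R, \qquad |X| \le v(|H| + |\tau|).
\end{align}
Our task is therefore to estimate $R$. The following pointwise inequality is the decisive step.

\begin{lemma}\label{lm:Y}
The vector field $Y \defs M \nabla \phi - \Delta \phi \nabla \phi + 2(\phi^2 X - a \nabla \phi)$ satisfies
\begin{align*}
  \nabla \cdot Y \ge \tfrac14 |M|^2 + 2 \phi^2 |H|^2 - 8 |M| |\tau| - 8|\tau|^2
  \quad \text{and} \quad
  |Y| \le c v \big(|M| + \phi |H| + |\tau|\big).
\end{align*}
\end{lemma}
\begin{proof}
We have $M \nabla \phi = \nabla^2 \phi \nabla \phi - n \nabla \phi$ and $\nabla n \cdot \nabla \phi = \frac2\phi \nabla \phi \cdot \nabla^2 \phi \nabla \phi - n^2$. Therefore
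\begin{align*}
  \nabla \cdot (M \nabla \phi - \Delta \phi \nabla \phi)
  = |\nabla^2 \phi|^2 - \nabla n \cdot \nabla \phi - (\Delta \phi)^2 - n \Delta \phi
  = |M|^2 - (\Delta \phi)^2 - n \Delta \phi.
\end{align*}
From $\nabla a \cdot \nabla \phi = an + \phi \nabla \phi \cdot \nabla v^2$ and \eqref{eq:X} we obtain
\begin{align*}
  \nabla \cdot (\phi^2 X - a \nabla \phi) = \phi^2 \big(|H|^2 - |\tau|^2 - R\big) - 2 \phi \nabla \phi \cdot f - a \Delta \phi - an.
\end{align*}
We add twice the second identity to the first and insert $\Delta \phi = \tau_3 - a$, which gives
\begin{align*}
  \nabla \cdot Y = |M|^2 + 2 \phi^2 |H|^2 + (a^2 - 2 \phi^2 R) - an - \tau_3^2 - 2 \phi^2 |\tau|^2 - n \tau_3 - 4 \phi \nabla \phi \cdot f.
\end{align*}
Here $a^2 \ge 2\phi^2 R$ by \eqref{eq:R}. Moreover, $\phi \le 1$, and $|\nabla \phi| \le v$ implies $|\phi \nabla \phi \cdot f| \le a |\tau|$. Thus
\begin{align*}
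  \nabla \cdot Y \ge |M|^2 + 2 \phi^2 |H|^2 - \tfrac14 (a + n)^2 - 3|\tau|^2 - 4(a + n)|\tau|,
\end{align*}
and \eqref{eq:an} yields the first claim. The second follows from $|\nabla \phi| \le v$, $|\Delta \phi| \le |\tau| + a$, \eqref{eq:an} and \eqref{eq:X}.
\end{proof}

Integration now leads to the inequality announced in the introduction.

\begin{lemma}\label{lm:coer}
Inequality \eqref{eq:intro:coer} holds for all $\zeta \in C_c^\infty(\R^3)$. If $\nabla d \in L^2$, then
\begin{align}\label{eq:coer:global}
  \|H\|_2 + \|\nabla d\|_6 \le c \|\tau\|_2.
\end{align}
\end{lemma}
\begin{proof}
We insert Lemma~\ref{lm:Y} into $\int \zeta^2 \nabla \cdot Y = -2 \int \zeta \nabla \zeta \cdot Y$. By Young's inequality,
\begin{align}\label{eq:M}
  \int \zeta^2 |M|^2 \le c \int \zeta^2 |\tau|^2 + c \int |\nabla \zeta|^2 v^2.
\end{align}
The transpose of $\nabla d$ maps the vector $e_3 - \phi d \in d^\perp$, whose squared length is $1 - \phi^2$, to $\nabla \phi$. Hence $(1 - \phi^2) \sigma_2^2 \le |\nabla \phi|^2$, so that $\sigma_2^2 \le |\nabla \phi|^2 + \phi^2 v^2$. In view of \eqref{eq:R} and \eqref{eq:an}, this shows
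\begin{align*}
  R \le 2 v^2 \sigma_2^2 \le 2an + 2a^2 \le c \big(|M|^2 + |\tau|^2\big).
\end{align*}
Testing \eqref{eq:X} with $\zeta^2$ therefore gives
\begin{align*}
  \int \zeta^2 |H|^2 \le c \int \zeta^2 \big(|M|^2 + |\tau|^2\big) + 2 \int |\zeta| |\nabla \zeta| v \big(|H| + |\tau|\big),
\end{align*}
and \eqref{eq:intro:coer} follows from \eqref{eq:M} and Young's inequality. For \eqref{eq:coer:global}, we let $\zeta \to 1$ with $\|\nabla \zeta\|_\infty \to 0$ and use $\|v\|_6 \le c \|\nabla v\|_2 \le c\|H\|_2$.
\end{proof}

\section{A differential inequality for the rebalanced functional}\label{sec:odi}
For $\eps \in (0, 1)$, we introduce
\begin{align*}
  y_\eps \defs y_{1\eps}^{1/3} + y_{2\eps}, \quad
  y_{1\eps} \defs \eps^3 + \int |\nabla d_\eps|^6, \quad
  y_{2\eps} \defs \int |\nabla u_\eps|^2, \quad
  z_\eps \defs \eps + \int |\nabla u_\eps|^2 + \int |\tau_\eps|^2,
\end{align*}
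and $Z_\eps \defs \int v_\eps^4 |H_\eps|^2$. The summand $\eps^3$ only serves to make $y_\eps$ positive and differentiable. The next estimate parallels the treatment of the signal gradient in \cite[Section~3]{Fuest}.

\begin{lemma}\label{lm:y1}
For all $\eps \in (0, 1)$, we have $(y_{1\eps}^{1/3})' + y_{1\eps}^{-2/3} Z_\eps \le c y_\eps^3$ in $(0, \infty)$.
\end{lemma}
\begin{proof}
We test \eqref{eq:bochner} with $3v^4$. Since $\nabla \cdot b = 0$, $\int v^4 \Delta v^2 \le 0$ and $2R \le v^4$, this gives
\begin{align*}
  y_1' + 6Z \le 3 \int v^8 + 6 \int |\nabla b| v^6.
\end{align*}
Sobolev's inequality for $v^3$ and \eqref{eq:basic} show that $\int v^{18} \le c Z^3$. By H\"older's inequality,
\begin{align*}
  \int v^8 \le c y_1^{5/6} Z^{1/2}
  \qquad \text{and} \qquad
  \int |\nabla b| v^6 \le y_2^{1/2} \Big(\int v^{12}\Big)^{1/2} \le c y_2^{1/2} y_1^{1/4} Z^{3/4}.
\end{align*}
Young's inequality yields $y_1' + 3Z \le c y_1 (y_1^{2/3} + y_2^2)$, which we multiply by $\frac13 y_1^{-2/3}$.
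\end{proof}

The weighted dissipation just gained is what absorbs the elastic force.

\begin{lemma}\label{lm:y2}
For all $\eps \in (0, 1)$, we have $y_{2\eps}' \le y_{1\eps}^{-2/3} Z_\eps + c y_\eps^3 + 3 z_\eps y_\eps^2$ in $(0, \infty)$.
\end{lemma}
\begin{proof}
Testing the fluid equation with $-\Delta u$ removes all gradients, so that by \eqref{eq:basic}
\begin{align*}
  y_2' + \|\Delta u\|_2^2 \le 2 \|(b \cdot \nabla) u\|_2^2 + 2 \int v^2 |\tau|^2.
\end{align*}
The first term on the right is at most $2\|b\|_6^2 \|\nabla u\|_3^2 \le c y_2^{3/2} \|\Delta u\|_2 \le \|\Delta u\|_2^2 + c y_2^3$. For the second, we use $|\tau|^2 \le 3|H|^2$ to find
\[
  2 \int v^2 |\tau|^2 \le 2 (3Z)^{1/2} \|\tau\|_2 \le y_1^{-2/3} Z + 3 y_1^{2/3} \|\tau\|_2^2. \qedhere
\]
\end{proof}

Together with Section~\ref{sec:coer}, these lemmata provide both properties needed for Leray's argument.

\begin{lemma}\label{lm:odi}
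There is an absolute constant $K > 0$ such that
\begin{align*}
  y_\eps \le K z_\eps \quad \text{and} \quad y_\eps' \le K z_\eps y_\eps^2 \qquad \text{in $(0, \infty)$ for all $\eps \in (0, 1)$}.
\end{align*}
\end{lemma}
\begin{proof}
The first inequality follows from \eqref{eq:coer:global}. It allows us to replace $y^3$ by $c z y^2$ in the sum of the estimates from Lemmata~\ref{lm:y1} and~\ref{lm:y2}, which gives the second.
\end{proof}

\section{Limits of the solutions and of their dissipation}\label{sec:limit}
We work with the following notion of solution.

\begin{definition}\label{def:sol}
Let $Q \defs \R^3 \times (0, \infty)$. A triple $(u, d, P)$ with $|d| = 1$ a.e.,
\begin{align*}
  d \in C([0, \infty); L^2_{\mathrm{loc}}), \quad (u, \nabla d) \in C_w([0, \infty); L^2), \quad \nabla u, \tau \in L^2(Q) \quad \text{and} \quad P \in L^{5/3}(Q)
\end{align*}
is a \emph{global weak energy solution} of \eqref{prob} if it attains the initial data, solves the differential equations in $\mathcal D'(Q)$ and satisfies
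\begin{align*}
  \frac12 \int \big(|u|^2 + |\nabla d|^2\big)(\cdot, t) + \int_0^t \!\! \int \big(|\nabla u|^2 + |\tau|^2\big) \le \mathcal E_0 \qquad \text{for all $t > 0$}.
\end{align*}
\end{definition}

Thanks to Lemma~\ref{lm:coer}, compactness of $\nabla d_\eps$ requires no blow-up analysis.

\begin{lemma}\label{lm:limit}
There are a sequence $\eps_j \searrow 0$, a global weak energy solution $(u, d, P)$ with $d_3 \ge 0$ and $\nabla d \in L^2((0, \infty); L^6)$, and a nonnegative measure $m$ on $(0, \infty)$ of total mass at most $\mathcal E_0$ such that, as $\eps = \eps_j \searrow 0$,
\begin{gather*}
  U_\eps \to U \text{ in } L^3_{\mathrm{loc}}(\overline Q), \qquad U_\eps(t) \rightharpoonup U(t) \text{ in $L^2$ for all $t \ge 0$}, \qquad P_\eps \rightharpoonup P \text{ in } L^{5/3}(Q), \\
  (\nabla u_\eps, H_\eps) \rightharpoonup (\nabla u, H) \text{ in } L^2(Q), \qquad z_\eps \, \mathrm dt \to m \text{ vaguely}.
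\end{gather*}
Moreover, $P = (-\Delta)^{-1} \nabla \cdot \nabla \cdot (u \otimes u + G)$.
\end{lemma}
\begin{proof}
By \eqref{eq:energy} and \eqref{eq:coer:global}, $(\nabla u_\eps, H_\eps)$ is bounded in $L^2(Q)$, and $U_\eps$ is bounded in $L^\infty((0, \infty); L^2) \cap L^2((0, \infty); L^6)$ and hence in $L^{10/3}(Q)$. So all quadratic terms are bounded in $L^{5/3}(Q)$, and by the Calder\'on--Zygmund inequality the same holds for $P_\eps$.

Consequently, $\nabla U_\eps$ and $d_{\eps t}$ are bounded in $L^{5/3}_{\mathrm{loc}}(\overline Q)$, and $U_{\eps t}$ is bounded in $L^{5/3}((0, T); W^{-1, 5/3}(B))$ for all $T > 0$ and all balls $B$. The Aubin--Lions lemma, interpolation with the $L^{10/3}$ bound and the Arzel\`a--Ascoli theorem provide a sequence along which $U_\eps$ converges in $L^3_{\mathrm{loc}}(\overline Q)$ and in $C_w([0, T]; L^2)$, and $d_\eps$ converges in $C([0, T]; L^2(B))$.

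This identifies the limits of all nonlinear terms, including those in $H_\eps$ and $P_\eps$. The energy inequality and the existence of $m$ follow from \eqref{eq:energy}, weak lower semicontinuity and $\frac12\|U_\eps(0)\|_2^2 \to \mathcal E_0$.
\end{proof}

We keep these objects fixed from now on, and define the open set
\begin{align*}
  E \defs \Big\{\, t > 0 \;\Big|\; \limsup_{j \to \infty} \sup_{I} y_{\eps_j} < \infty \text{ for some neighbourhood $I$ of $t$} \,\Big\}
\end{align*}
as well as $S \defs (0, \infty) \setminus E$.

\begin{lemma}\label{lm:smooth}
The functions $u$, $d$ and $P$ have representatives in $C^\infty(\R^3 \times E)$.
\end{lemma}
\begin{proof}
Since $\|U_\eps\|_6^2 \le c y_\eps$, Lemma~\ref{lm:smoothing} shows that $U \in L^\infty_{\mathrm{loc}}(E; W^{k, 2})$ for all $k$. The formula for $P$ gives the same for the pressure, and the time derivatives are obtained inductively from the equations.
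\end{proof}

\section{Estimating the temporal singular set}\label{sec:time}
We first show that every time in $S$ is preceded by a definite amount of dissipation. As $m$ might charge $S$, it is important to obtain this on open intervals.

\begin{lemma}\label{lm:lower}
If $\beta \in S$ and $0 \le \alpha < \beta$, then $m((\alpha, \beta)) \ge \frac{1}{2K} (\beta - \alpha)^{1/2}$.
\end{lemma}
\begin{proof}
Suppose not. After increasing $\alpha$ slightly, we have $\alpha > 0$ and $m([\alpha, \beta)) < \frac{1}{2KL}$, where $\ell \defs \beta - \alpha$ and $L \defs \ell^{-1/2}$. By Lemma~\ref{lm:smoothing}, there is $C_1 > 0$, independent of $\eps$ and $t$, such that
\begin{align}\label{eq:zbound}
  z_\eps(t) \le C_1 \qquad \text{whenever $y_\eps \le 4L$ in $[t - \tfrac\ell4, t]$}.
\end{align}
Put $\delta \defs \min\{\frac\ell4, \frac{1}{8KLC_1}\}$ and $\beta' \defs \beta - \frac\delta2$. For all sufficiently small $\eps = \eps_j$, vague convergence gives $\int_\alpha^{\beta'} z_\eps < \frac{1}{2KL}$. Hence there is $t_\eps \in [\alpha, \alpha + \frac\ell2]$ with $y_\eps(t_\eps) \le K z_\eps(t_\eps) \le \frac{1}{L\ell} = L$. Lemma~\ref{lm:odi} states that $(1/y_\eps)' \ge -K z_\eps$, and therefore $y_\eps \le 2L$ in $[t_\eps, \beta']$.

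Note that $\beta' - \frac\ell4 \ge t_\eps$. If $t \in [\beta', \beta' + \delta]$ and $y_\eps \le 4L$ in $[\beta', t]$, then \eqref{eq:zbound} thus implies
\begin{align*}
  \frac{1}{y_\eps(t)} \ge \frac{1}{2L} - K C_1 \delta \ge \frac{3}{8L}.
\end{align*}
By continuity, $y_\eps \le 4L$ throughout $[\beta', \beta' + \delta]$. This is a neighbourhood of $\beta$, contradicting $\beta \in S$.
\end{proof}

From here we can follow the classical route of \cite{Leray} and \cite{Scheffer}.

\begin{lemma}\label{lm:time}
We have $T_\star \defs \sup (S \cup \{0\}) \le 4K^2 \mathcal E_0^2$. The components $I_\iota$ of $E \cap (0, T_\star)$ satisfy $\sum_\iota |I_\iota|^{1/2} \le 2K \mathcal E_0$, and $\mathcal H^{1/2}(S) = 0$.
\end{lemma}
\begin{proof}
The first claim is Lemma~\ref{lm:lower} with $\alpha = 0$. The right endpoint of each $I_\iota$ lies in $S$, so that $|I_\iota|^{1/2} \le 2K m(I_\iota)$, which gives the second. For a.e.\ $\beta > 0$, the quotient $m((\beta - r, \beta))/r$ stays bounded as $r \searrow 0$. Hence Lemma~\ref{lm:lower} also shows that $|S| = 0$.

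Removing the $I_\iota$ with $\iota \le N$ from $[0, T_\star]$ leaves finitely many compact intervals $F_i$ which cover $S$. As $|S| = 0$, the length of $F_i$ is the sum of the lengths of the $I_\iota$ it contains. Thus $\sum_i |F_i|^{1/2} \le \sum_{\iota > N} |I_\iota|^{1/2}$, and the right-hand side tends to $0$ as $N \to \infty$.
\end{proof}

\section{Estimating the spatio-temporal singular set}\label{sec:spacetime}
Let $\Theta \defs |\nabla u|^2 + |H|^2 \in L^1(Q)$. The local form of Lemma~\ref{lm:coer} yields a local energy inequality with this full dissipation density.

\begin{lemma}\label{lm:lei}
For $\zeta \in C_c^\infty(Q)$, $\varphi \defs \zeta^2$ and $t > 0$, we have
\begin{align*}
  \int (|U|^2 \varphi)(\cdot, t) + \int_0^t \!\! \int \Theta \varphi
  &\le c \int_0^t \!\! \int |U|^2 \big(|\varphi_t| + |\nabla^2 \varphi| + |\nabla \zeta|^2\big) \\
  &\quad + c \left| \int_0^t \!\! \int \big((\tfrac12 |U|^2 + P) u + Gu\big) \cdot \nabla \varphi \right|.
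\end{align*}
\end{lemma}
\begin{proof}
We test the sum of \eqref{eq:loc:d} and \eqref{eq:loc:u} with $\varphi$ and use $f = \nabla \cdot (G - \frac12 v^2 \mathrm{Id})$. For the approximate solutions, this gives
\begin{align*}
  &\frac12 \int (|U|^2 \varphi)(\cdot, t) + \int_0^t \!\! \int \big(|\nabla u|^2 + |\tau|^2\big) \varphi
  = \int_0^t \!\! \int \Big( \tfrac12 |U|^2 \varphi_t + \tfrac12 (|u|^2 - v^2) \Delta \varphi + G : \nabla^2 \varphi \Big) \\
  &\qquad + \int_0^t \!\! \int \big( \tfrac12 |u|^2 b + (P + \tfrac12 J v^2) u + Gb \big) \cdot \nabla \varphi
  + \int_0^t \!\! \int f \cdot \big(\varphi J u - J(\varphi u)\big).
\end{align*}
The last term vanishes as $\eps \searrow 0$. Indeed, $\|f\|_{3/2} \le \|v\|_6 \|\tau\|_2 \le c z_\eps$ by \eqref{eq:coer:global}, while
\[
  \|\varphi J u - J(\varphi u)\|_3 \le \eps \|\nabla \varphi\|_\infty \big\| J|u| \big\|_3 \le c \eps^{1/2} \|\nabla \varphi\|_\infty \|u\|_2.
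\]
The other terms on the right converge by Lemma~\ref{lm:limit}. On the left, we apply \eqref{eq:intro:coer} and then weak lower semicontinuity.
\end{proof}

For $(x_0, t_0) \in Q$ and $0 < r < \sqrt{t_0}$, let $B_r \defs B_r(x_0)$ and $Q_r \defs B_r \times (t_0 - r^2, t_0 + r^2)$, and let $[g]_r(t)$ be the mean of $g(\cdot, t)$ over $B_r$. We use the scale-invariant quantities
\begin{align*}
  \sA(r) &\defs \sup_{|t - t_0| < r^2} \frac1r \int_{B_r} |U|^2, &
  \sB(r) &\defs \frac1r \int_{Q_r} \Theta, \\
  \sC(r) &\defs \frac1{r^2} \int_{Q_r} |U|^3, &
  \sD(r) &\defs \frac1{r^2} \int_{Q_r} |P - [P]_r|^{3/2}.
\end{align*}
They obey the inequalities familiar from \cite{Lin98} and \cite{LS}, up to an additional term $\sA \sB^{1/2}$ caused by the elastic stress.

\begin{lemma}\label{lm:scaled}
Let $0 < \rho < \sqrt{t_0}$ and $\theta \in (0, \frac12]$. With all right-hand sides evaluated at $\rho$,
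\begin{align}
  \sC(\theta\rho) &\le c \theta^3 \sA^{3/2} + c \theta^{-2} (\sA\sB)^{3/4}, \label{eq:C}\\
  \sD(\theta\rho) &\le c \theta^{5/2} \sD + c \theta^{-2} \min\{\sC, (\sA\sB)^{3/4}\}, \label{eq:D}\\
  \sA(\tfrac\rho2) + \sB(\tfrac\rho2) &\le c \big( \sC^{2/3} + \sD^{4/3} + \min\{\sC, \sA\sB + \sA\sB^{1/2}\} \big). \label{eq:A}
\end{align}
\end{lemma}
\begin{proof}
By scaling, we may take $\rho = 1$. The solution is smooth for a.e.\ $t$, so \eqref{eq:basic} applies at these times. In particular, $g \defs |U|$ satisfies $|\nabla g|^2 \le \Theta$, and
\[
  \int_{B_\theta} g^3 \le c \theta^3 \sA^{3/2} + c \int_{B_1} |g - [g]_1|^3 \le c \theta^3 \sA^{3/2} + c \sA^{3/4} \Big(\int_{B_1} \Theta\Big)^{3/4}
\]
by the Gagliardo--Nirenberg inequality. Integrating in time gives \eqref{eq:C}.

If $F$ is any of $u \otimes u$, $G$ and $|U|^2$, then $|F| \le |U|^2$ and $|\nabla F| \le c |U| \Theta^{1/2}$. The Poincar\'e--Sobolev inequality in $W^{1, 1}(B_1)$ hence yields
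\begin{align}\label{eq:osc}
  \int_{Q_1} |F - [F]_1|^{3/2} \le c \min\{\sC, (\sA\sB)^{3/4}\}.
\end{align}
For $F = u \otimes u + G$, let $P_1 \defs (-\Delta)^{-1} \nabla \cdot \nabla \cdot (\mathbf 1_{B_1} (F - [F]_1))$. By the Calder\'on--Zygmund inequality, $\int_{Q_1} |P_1|^{3/2}$ is bounded by a multiple of the right-hand side of \eqref{eq:osc}. Since $h \defs P - [P]_1 - P_1$ is harmonic in $B_1$, we have $\int_{B_\theta} |h - [h]_\theta|^{3/2} \le c \theta^{9/2} \int_{B_1} |h|^{3/2}$, and \eqref{eq:D} follows.

Finally, we apply Lemma~\ref{lm:lei} with $\zeta \in C_c^\infty(Q_1)$ equal to $1$ in $Q_{1/2}$. The first term on its right-hand side is at most $c \sC^{2/3}$. As $\nabla \cdot u = 0$, we may replace $P$ by $P - [P]_1$, so the pressure contributes at most $c \sC^{1/3} \sD^{2/3}$. The remaining flux is at most $c \sC$. Alternatively, we subtract the means of $|U|^2$ and $G$, which by \eqref{eq:osc} leaves $c \sC^{1/3} (\sA\sB)^{1/2}$. The mean of $|U|^2$ does not contribute, and that of $G$ contributes at most
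\[
  \int_{t_0 - 1}^{t_0 + 1} \left| \int [G]_1 u \cdot \nabla \varphi \right| = \int_{t_0 - 1}^{t_0 + 1} \left| \int \varphi\, [G]_1 : \nabla u \right| \le c \sA \sB^{1/2}.
\]
Young's inequality now gives \eqref{eq:A}.
\end{proof}

The first regularity criterion is obtained by comparison with the heat equation.

\begin{lemma}\label{lm:eps1}
There is an absolute constant $\delta_1 > 0$ such that $\sC(\rho) + \sD(\rho) \le \delta_1$ for some $\rho \in (0, \sqrt{t_0})$ implies $U \in L^\infty(Q_{\rho/2})$.
\end{lemma}
\begin{proof}
Again let $\rho = 1$, and suppose that $\gamma \defs \sC(1) + \sD(1) \le 1$. By \eqref{eq:A} and the Gagliardo--Nirenberg inequality for $|U|$, we have $\|U\|_{L^{10/3}(Q_{1/2})} \le c \gamma^{1/3}$. According to \eqref{prob},
\begin{align}\label{eq:heat}
  U_t - \Delta U = \nabla \cdot N, \qquad |N| \le c \big(|U|^2 + |P - \bar P|\big),
\end{align}
where the function $\bar P = \bar P(t)$ can be chosen freely.

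Take $\bar P = [P]_1$. Let $\Gamma$ be the heat kernel, extended by zero for $t < 0$, and set $V \defs \Gamma * \nabla \cdot (\mathbf 1_{Q_1} N)$, with convolution in space-time. Young's convolution inequality gives $\|V\|_{L^{3/2}(Q_1)} \le c \gamma^{2/3}$. As $U - V$ is caloric in $Q_1$,
\[
  \|U - V\|_{L^\infty(Q_{1/2})} \le c \big(\sC(1)^{1/3} + \gamma^{2/3}\big).
\]
Thus $\|V\|_{L^{10/3}(Q_{1/2})} \le c \gamma^{1/3}$, and interpolation yields $\int_{Q_{1/2}} |V|^3 \le c \gamma^{2/11} \gamma^{10/11}$. It follows that
\[
  \sC(\theta) \le c \theta^3 \sC(1) + c \theta^{-2} \gamma^{12/11} \qquad \text{for all $\theta \in (0, \tfrac12]$}.
\]
By \eqref{eq:D}, the function $\Psi \defs \sC + \theta^{9/2} \sD$ therefore satisfies
\[
  \Psi(\theta) \le c \theta^{5/2} \Psi(1) + c \theta^{-7} \Psi(1)^{12/11}.
\]
We fix $\theta$ so small that $c \theta^{1/2} \le \frac12$. Then $\Psi(\theta) \le \theta^2 \Psi(1)$ whenever $\Psi(1)$ lies below an absolute threshold.

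If $\delta_1$ is small enough, this estimate can be rescaled and iterated at every centre in $Q_{1/2}$, starting from the radius $\frac12$. For all cylinders with such a centre and with radius $r \le \frac12$, we obtain $\sC(r) + \sD(r) \le c r^2$. By H\"older's inequality,
\begin{align}\label{eq:morrey}
  r^{-4} \int_{Q_r} \big(|U|^2 + |P - [P]_r|\big) \le c r^{1/3}.
\end{align}
Let $\chi \in C_c^\infty(B_1(0) \times (-1, 1))$ equal $1$ near the origin, and set $\Gamma_k(x, t) \defs \chi(2^k x, 4^k t) \Gamma(x, t)$. Then $(\partial_t - \Delta) \Gamma_1$ is the sum of the Dirac mass and a smooth function $\omega$ with compact support. Since $\|\nabla \Gamma_k\|_{L^1} \to 0$, \eqref{eq:heat} shows that a.e.\ in $Q_{1/2}$,
\[
  U = - \omega * U + \sum_{k \ge 1} \nabla (\Gamma_k - \Gamma_{k+1}) * N.
\]
With $r = 2^{-k}$, the $k$-th kernel is supported in $B_r(0) \times [0, r^2)$, is bounded by $c r^{-4}$ and has spatial integral zero at each time. In the $k$-th summand we may thus replace $\bar P$ by the mean of $P$ over the ball of radius $r$ around the point of evaluation. By \eqref{eq:morrey}, this summand is at most $c 2^{-k/3}$, and so $U$ is bounded in $Q_{1/2}$.
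\end{proof}

The second criterion involves only the dissipation.

\begin{lemma}\label{lm:eps2}
There is an absolute constant $\delta_2 > 0$ such that $\limsup_{r \searrow 0} \sB(r) < \delta_2$ implies $(x_0, t_0) \notin \Sigma$.
\end{lemma}
\begin{proof}
Suppose that $\sB \le \delta_2 \le 1$ in $(0, \rho_0]$, and put $\Lambda \defs \sA + \sD^{4/3}$. Let $\rho \le \rho_0$ and $\theta \le \frac14$. We apply \eqref{eq:A} at the radius $2\theta\rho$, and estimate the resulting terms by \eqref{eq:C}, \eqref{eq:D} and $\sA(2\theta\rho) \le \theta^{-1} \sA(\rho)$. This gives
\begin{align*}
  \Lambda(\theta\rho)
  &\le c \Big( \theta^2 \sA + \theta^{-4/3} (\delta_2 \sA)^{1/2} + \theta^{10/3} \sD^{4/3} + \theta^{-8/3} \delta_2 \sA + \theta^{-1} \delta_2^{1/2} \sA \Big)(\rho) \\
  &\le c \big(\theta^2 + \theta^{-3} \delta_2^{1/2}\big) \Lambda(\rho) + c \theta^{-5} \delta_2.
\end{align*}
Choosing first $\theta$ and then $\delta_2$ small, we make the coefficient of $\Lambda(\rho)$ at most $\frac12$. Hence $\limsup_{k \to \infty} \Lambda(\theta^k \rho_0) \le c \theta^{-5} \delta_2$. After reducing $\delta_2$ once more, \eqref{eq:C} and \eqref{eq:D} show that $\sC + \sD \le \delta_1$ at the radius $\frac12 \theta^k \rho_0$ for large $k$, so that Lemma~\ref{lm:eps1} applies.
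\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We take the solution from Lemma~\ref{lm:limit}. Part~(i) is contained in Lemmata~\ref{lm:smooth} and~\ref{lm:time}. These also show that $\Sigma \subseteq \R^3 \times S$ is a Lebesgue null set.

Let $O \subseteq Q$ be an open set containing $\Sigma$. By Lemma~\ref{lm:eps2}, each point of $\Sigma$ is the centre of arbitrarily small cylinders $Q_r \subseteq O$ with $r \le \frac{2}{\delta_2} \int_{Q_r} \Theta$. Vitali's covering lemma for the parabolic metric therefore gives $\mathcal P^1(\Sigma) \le c \int_O \Theta$. Since $\Theta \in L^1(Q)$ and $|O|$ can be made arbitrarily small, part~(ii) follows.
\end{proof}

\begin{thebibliography}{99}
\footnotesize
\bibitem{CKN} L.~Caffarelli, R.~Kohn, L.~Nirenberg: Partial regularity of suitable weak solutions of the Navier--Stokes equations. \emph{Comm. Pure Appl. Math.} 35 (1982), 771--831.
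\bibitem{CLWW} X.~Chen, S.~Li, L.~Wang, W.~Wang: Hausdorff measure for the singularity set of the 3D chemotaxis-Navier--Stokes equations. arXiv:2312.11224.
\bibitem{Choi} H.~I.~Choi: On the Liouville theorem for harmonic maps. \emph{Proc. Amer. Math. Soc.} 85 (1982), 91--94.
\bibitem{Fuest} M.~Fuest: Upper estimates for the Hausdorff dimension of the temporal singular set in chemotaxis-fluid systems. arXiv:2402.16582.
\bibitem{HW} J.~Hineman, C.~Wang: Well-posedness of nematic liquid crystal flow in $L^3_{\mathrm{uloc}}(\R^3)$. \emph{Arch. Ration. Mech. Anal.} 210 (2013), 177--218.
\bibitem{Hong} M.-C.~Hong: Global existence of solutions of the simplified Ericksen--Leslie system in dimension two. \emph{Calc. Var. Partial Differential Equations} 40 (2011), 15--36.
\bibitem{HLLW} T.~Huang, F.~Lin, C.~Liu, C.~Wang: Finite time singularity of the nematic liquid crystal flows in dimension three. \emph{Arch. Ration. Mech. Anal.} 221 (2016), 1223--1254.
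\bibitem{JJW} F.~Jiang, S.~Jiang, D.~Wang: On multi-dimensional compressible flows of nematic liquid crystals with large initial energy in a bounded domain. \emph{J. Funct. Anal.} 265 (2013), 3369--3397.
\bibitem{LS} O.~A.~Ladyzhenskaya, G.~A.~Seregin: On partial regularity of suitable weak solutions to the three-dimensional Navier--Stokes equations. \emph{J. Math. Fluid Mech.} 1 (1999), 356--387.
\bibitem{LLZ} Z.~Lei, D.~Li, X.~Zhang: Remarks of global wellposedness of liquid crystal flows and heat flows of harmonic maps in two dimensions. \emph{Proc. Amer. Math. Soc.} 142 (2014), 3801--3810.
\bibitem{Leray} J.~Leray: Sur le mouvement d'un liquide visqueux emplissant l'espace. \emph{Acta Math.} 63 (1934), 193--248.
\bibitem{LY} P.~Li, S.-T.~Yau: On the parabolic kernel of the Schr\"odinger operator. \emph{Acta Math.} 156 (1986), 153--201.
\bibitem{Li} X.~Li: Sharp nonuniqueness for the Vlasov--Navier--Stokes system. arXiv:2611.18554.
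\bibitem{Lin89} F.~Lin: Nonlinear theory of defects in nematic liquid crystals; phase transition and flow phenomena. \emph{Comm. Pure Appl. Math.} 42 (1989), 789--814.
\bibitem{Lin98} F.~Lin: A new proof of the Caffarelli--Kohn--Nirenberg theorem. \emph{Comm. Pure Appl. Math.} 51 (1998), 241--257.
\bibitem{LLW} F.~Lin, J.~Lin, C.~Wang: Liquid crystal flows in two dimensions. \emph{Arch. Ration. Mech. Anal.} 197 (2010), 297--336.
\bibitem{LL} F.~Lin, C.~Liu: Partial regularity of the dynamic system modeling the flow of liquid crystals. \emph{Discrete Contin. Dyn. Syst.} 2 (1996), 1--22.
\bibitem{LW} F.~Lin, C.~Wang: Global existence of weak solutions of the nematic liquid crystal flow in dimension three. \emph{Comm. Pure Appl. Math.} 69 (2016), 1532--1571.
\bibitem{Scheffer} V.~Scheffer: Turbulence and Hausdorff dimension. In: \emph{Turbulence and Navier--Stokes Equations}, Lecture Notes in Math. 565, Springer, 1976, 174--183.
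\bibitem{Winkler} M.~Winkler: Does Leray's structure theorem withstand buoyancy-driven chemotaxis interaction? \emph{J. Eur. Math. Soc.} 25 (2023), 1423--1456.
\end{thebibliography}

\end{document}
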